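\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,esint}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newcommand{\re}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}
\title{Fast coarsening in the Cahn--Hilliard equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cahn--Hilliard equation, coarsening rates, interpolation inequalities, pattern formation.}
\begin{abstract}
Kohn and Otto deduced from an interpolation inequality that, on average in time, solutions of the Cahn--Hilliard equation do not coarsen faster than $t^{1/3}$. We show that the corresponding pointwise bound is false in every dimension, and that the optimal pointwise exponent is $1/2$. The fast solutions are selected by the Borsuk--Ulam theorem. The main analytic ingredient is a new Lyapunov functional, which counts transition layers and remains monotone through their collisions.
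\end{abstract}
\maketitle

\section{Introduction}

In this paper we determine how fast a critical binary mixture can coarsen. We consider the Cahn--Hilliard equation
\begin{equation}\label{CH}
\partial_tu=\Delta\mu,\qquad \mu=-\Delta u+W'(u),\qquad W(u)=\tfrac18(1-u^2)^2,
\end{equation}
for periodic functions on $[0,\Lambda]^d$ with zero mean. Other normalizations of the quartic potential differ from this one by a rescaling of $x$ and $t$. The size of the pattern is measured by $1/E$ or by $L$, where
$$E=\fint\tfrac12|\nabla u|^2+W(u),\qquad L=\Big(\fint||\nabla|^{-1}u|^2\Big)^{1/2}.$$
These quantities are linked by an interpolation inequality and by a dissipation inequality:
\begin{equation}\label{two}
EL\gtrsim1\quad\text{if }E\ll1,\qquad\qquad \dot L^2\le-\dot E .
\end{equation}
The first is due to Kohn and Otto \cite{KO}. It is the diffuse counterpart of the estimate $\|u\|_{4/3}^2\lesssim\|\nabla u\|_1\||\nabla|^{-1}u\|_2$, whose role in pattern formation is discussed by Cinti and Otto in \cite{CO}. From \eqref{two}, Kohn and Otto obtained a one-sided form of the $t^{1/3}$ law, with constants independent of $\Lambda$: if $\alpha>1$, $\beta\ge0$ and $\alpha+\beta<3$, then
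\begin{equation}\label{avg}
\fint_0^TE^\alpha L^{-\beta}\,dt\gtrsim T^{-\frac{\alpha+\beta}3}\qquad\text{for }T\gg L(0)^3\gg1\gg E(0).
\end{equation}
This is a substitute for the expected pointwise bounds
\begin{equation}\label{conj}
E(t)\gtrsim t^{-1/3},\qquad L(t)\lesssim t^{1/3}\qquad\text{for }t\gg L(0)^3\gg1\gg E(0).
\end{equation}
Whether \eqref{conj} holds has been open since \cite{KO}; see \cite{OG}, and Otto's recollection in \cite{EK}. Pointwise in time, \eqref{two} only gives $L(t)\le L(0)+(tE(0))^{1/2}$, and hence
\begin{equation}\label{half}
E(t)\gtrsim t^{-1/2},\qquad L(t)\lesssim t^{1/2}
\end{equation}
in the same regime. Our main result says that \eqref{half} has the right exponent.

\begin{teo}\label{main}
Let $d\ge1$ and $\gamma>0$. There is a constant $C$ such that, for every $\Lambda\ge C$, equation \eqref{CH} has a smooth solution with zero mean which satisfies
$$E(0)\le\frac C{\ln\Lambda},\qquad L(0)\le C\ln\Lambda,$$
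and
$$E(t)\le\frac2\Lambda,\qquad L(t)\ge\frac\Lambda C\qquad\text{for all }t\ge\Lambda^{2+\gamma}.$$
In particular both bounds in \eqref{conj} are false, and they remain false if $1/3$ is replaced by any exponent smaller than $1/2$.
\end{teo}

Some comments are in order.
\begin{itemize}
\item The solutions start from a fine lamellar pattern and demix completely in time $\Lambda^{2+\gamma}$. Thus \eqref{conj} fails during the whole period $\Lambda^{2+\gamma}\le t\ll\Lambda^3$.
\item They depend on one space variable, although coarsening in one dimension is typically only logarithmic. By continuous dependence, \eqref{conj} also fails on an open set of $d$-dimensional data. We make no claim about typical data, or about the Mullins--Sekerka limit.
\item In \cite{KO} the length $L$ is defined by duality with Lipschitz functions. That quantity is smaller than our $L$ and also satisfies \eqref{two}, so all our statements hold for it as well.
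\end{itemize}
The same solutions show that the threshold $\alpha=1$ in \eqref{avg} cannot be lowered.

\begin{cor}\label{cor}
Estimate \eqref{avg} is false whenever $0\le\alpha<1$, $\beta\ge0$ and $\alpha+\beta>0$.
\end{cor}

The proof of Theorem \ref{main} requires a monotonicity property of the number of transition layers. For second order equations this would follow from Sturm's theorem, which has no analogue for \eqref{CH}. For $d=1$ we introduce the pressure $p$ and the quantity $\rho$:
\begin{equation}\label{p}
p=\tfrac12u_x^2-W(u)+\mu u,\qquad\text{so that } p_x=u\mu_x;\qquad\qquad\rho=|\mu|+|p|.
\end{equation}
Where $\rho$ is small, $u$ consists of well separated layers. We fix $0<\eps\le\frac1{100}$, set
$$b=\Lambda^{-\eps},$$
and call a time $t>2/b$ \emph{quiet} if $\rho<b^4$ on $\re\times[t-1/b,t+1/b]$.

\begin{prop}\label{count}
Let $\Lambda\ge\Lambda_0(\eps)$ and let $u$ be a smooth $\Lambda$-periodic solution of \eqref{CH} on $\re\times(0,\infty)$. If $t_0<t_1\le t_0+\Lambda^3$ are quiet times, then $u(\cdot,t_1)$ has at most as many zeros per period as $u(\cdot,t_0)$. If the two numbers agree, then all zeros of $u(\cdot,t)$ are simple for every $t\in[t_0,t_1]$.
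\end{prop}

Nothing is assumed between $t_0$ and $t_1$, so any number of layers may collide there.

The motion of well separated layers was analyzed in \cite{ABF,BX,SW}. As in those works we compare $u$ with periodic equilibria, an idea that goes back to \cite{CP}. Connecting orbits for \eqref{CH} were obtained by topological methods in \cite{M,S}; the issue here is their transit time. Functionals built from monotone functions of the chemical potential were used in \cite{NP} for a viscous diffusion equation, where they are exactly monotone.

The plan of the paper is the following.
\begin{itemize}
\item Section 2 describes the mechanism heuristically.
\item Section 3 collects estimates on layered profiles at a fixed time.
\item Section 4 deduces Theorem \ref{main} and Corollary \ref{cor} from Proposition \ref{count}.
\item Sections 5 and 6 construct a modified energy and control the flux $\mu_x$.
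\item Section 7 proves Proposition \ref{count}.
\end{itemize}

\section{The mechanism: backward diffusion}

This section is heuristic and is not used in the proofs. Let $\ell_i$ be the lengths of the intervals between consecutive layers, and let $F_i$ be a fixed multiple of $e^{-\ell_i}$. To leading order (cf.\ \cite{BX}), the energy of $n$ layers is $n\sigma-\sum F_i$, where $\sigma=2/3$, and
$$4\dot\ell_i=\frac{F_{i+2}-F_i}{\ell_{i+1}}-\frac{F_i-F_{i-2}}{\ell_{i-1}}.$$
This is a backward diffusion equation. If the lengths are a small multiple of $\ln\Lambda$, it can carry mass across the system in a time only slightly larger than $\Lambda^2$. Usually it does not: short wavelengths grow first, neighboring layers annihilate, and the remaining ones freeze. One could look for exceptional solutions by reversing time, as is done for a lattice model in \cite{E}, but \eqref{CH} cannot be solved backwards.

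We count dimensions instead. Even profiles with at most $2N$ layers form a sphere, on which $u\mapsto-u$ is the antipodal map. The nearly frozen profiles with $2n$ layers fall into two antipodal classes, according to the sign of $u(0)$. If no trajectory visits both classes, then avoiding them costs one odd equation. The sphere is just large enough to avoid all $n$ with $1<n<N$. A trajectory which never freezes dissipates its energy quickly.

The energy alone does not exclude visits to both classes, because $\sum F_i$ is much larger than $\sigma$ and could pay for new layers. We therefore replace $F_i$ by a function of $F_i$ which is flat for $F_i\ll b$, and keep the true energy wherever layers collide.

\section{Layered profiles}

From now on $d=1$; solutions in higher dimension are obtained by adding dummy variables. We write $\cE=\Lambda E$ and $q=\frac12u_x^2+W(u)$. The layer $\tanh(x/2)$ has energy $\sigma=2/3$. We fix $r\in[\ln\Lambda,2\ln\Lambda]$ with $\Lambda/r\in\mathbb N$, and $R=C_0r$ with a large numerical constant $C_0$. The constants $c,C$ and those in $\lesssim$ may depend on $\eps$, and $o(1)$ refers to $\Lambda\to\infty$. A quantity is \emph{negligible} if it is $O(\Lambda^{-50})$. By the choice of $C_0$, all terms $e^{-cR}$ below are $O(\Lambda^{-100})$.

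For small $\mu$ let $u_\pm=u_\pm(\mu)$ be the roots of $W'=\mu$ near $\pm1$, and set
\begin{equation}\label{F}
F_\pm=\mu u_\pm-W(u_\pm)-p=\pm\mu-p+O(\mu^2),\qquad\text{so that }\ \partial_xF_\pm=(u_\pm-u)\mu_x .
\end{equation}
Near the origin $F=(F_+,F_-)$ can replace $(\mu,p)$ as coordinates, and $|F|\sim\rho$. We denote by $z(x)$ the distance from $x$ to the zeros of $u$.

\begin{lem}\label{shape}
Let $\rho\le\beta\ll1$ on an interval. At distance at least $C\ln\frac1\beta$ from its ends, the zeros of $u$ are simple, they are at least $\ln\frac1\beta-C$ apart, and
$$|u|=\tanh(z/2)+O(\sqrt\beta).$$
Let $I$ be a subinterval of length at least $1$ with no interior zero, and let $V$ be uniformly close to $W''(\tanh(z/2))$ on $I$. Then $-\partial_x^2+V$ is uniformly coercive on $H^1_0(I)$ and obeys the maximum principle, and $-v_{xx}+Vv=f$ implies
\begin{equation}\label{lin}
|v(x)|+|v_x(x)|\lesssim\int_Ie^{-c|x-x'|}|f(x')|\,dx'+\sum_{x'\in\partial I}e^{-c|x-x'|}|v(x')| .
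\end{equation}
\end{lem}

\begin{proof}
We have $u_x^2=\frac14(1-u^2)^2+O(\beta(1+|u|))$. Where $||u|-1|\ge C\sqrt\beta$, the function $u$ is therefore monotone, and we can separate variables. A branch with $|u|>1$ would blow up within distance $C\ln\frac1\beta$. A branch with $|u|<1$ passes through a zero and follows a translate of $\pm\tanh(x/2)$ up to $O(\sqrt\beta)$. This proves the first part.

Let $\tau=\tanh(z/2)$ and $\psi=\tau+\frac12(1-\tau^2)-\frac14\in[\frac14,\frac34]$. In $I$ we have
$$-\psi_{xx}+W''(\tau)\psi\ge\tau^3+\tfrac18(1-3\tau^2)\ge\tfrac1{10},$$
a possible corner of $\psi$ being concave. Hence $\psi$ and $\psi e^{\pm cx}$ are positive strict supersolutions for $-\partial_x^2+V$. This gives coercivity and a positive, exponentially decaying Green function.
\end{proof}

To each small $F$ with $F_\pm>0$ corresponds a periodic equilibrium, on which $\mu$ and $p$ are constant. Let $\ell_\pm$ be the lengths of its positive and negative intervals. Let $\lambda=\frac12(\ell_++\ell_-)$, $m$ and $e$ be the integrals of $1$, $u$ and $q$ from a minimum to the next maximum. The action $\nu=\int\sqrt{2(p+W-\mu u)}\,du$ satisfies $d\nu=\lambda\,dp-m\,d\mu$ and $e=\nu+\mu m-p\lambda$. Therefore
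\begin{equation}\label{gibbs}
de=\mu\,dm-p\,d\lambda .
\end{equation}
We shall use the following form of these complete elliptic integrals:
\begin{equation}\label{ell}
\begin{gathered}
\ell_\pm=-a_\pm\ln F_\pm+c_\pm,\qquad m=m_0+\tfrac12(\ell_+m_++\ell_-m_-),\\
e=\sigma-\tfrac12(F_++F_-)+e_0+\tfrac12(\ell_+e_++\ell_-e_-).
\end{gathered}
\end{equation}
All coefficients are analytic in $F$ near $0$, with $a_\pm(0)=1$ and $e_0,e_\pm=O(|F|^2)$. On $\{F_\pm=0\}$ one has $m_\pm=u_\pm$ and $e_\pm=W(u_\pm)$.

To see this, use near $u_\pm$ the Morse coordinate $y$ in which $u_x^2=y^2-2F_\pm$. For analytic $\phi$, termwise integration gives
$$\int_{\sqrt{2F}}^{y_0}\frac{\phi(y)\,dy}{\sqrt{y^2-2F}}=-\tfrac12a(F)\ln F+c(F),$$
with $a,c$ analytic and $a(0)=\phi(0)$. The terms of first order in $e$ are identified by integrating \eqref{gibbs} along rays from $F=0$.

In the range $cr\le\ell_\pm\le5R$, each of the pairs $F$, $(\ell_+,\ell_-)$ and $(m,\lambda)$ is thus a system of coordinates, and $F_\pm\sim e^{-\ell_\pm}$.

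Now let $h_j$ be a zero of $u$ such that $\rho\le b^{1/4}$ within distance $r^2$ of it. Let $u_j$ be the equilibrium which vanishes at $h_j$, has the same signs as $u$ near $h_j$, and whose lengths are those of the two intervals of $u$ adjacent to $h_j$, truncated at $3R$. We denote its parameters by $F^j,\mu_j,p_j,m_j$, and so on. The \emph{cell} $C_j$ is the set of points within distance $R$ of $h_j$ which have $h_j$ as a nearest zero. We put $E_j=\int_{C_j}q$.

\begin{lem}\label{comp}
Up to negligible terms, which are absent if both adjacent intervals have length at most $2R$, we have
\begin{gather}
|\mu(h_j)-\mu_j|+|p(h_j)-p_j|\lesssim\int_{h_j-3R}^{h_j+3R}e^{-c|x-h_j|}|\mu_x|,\qquad
\|u-u_j\|_{C^1(C_j)}\lesssim\int_{h_j-3R}^{h_j+3R}|\mu_x|,\label{GT}\\
E_j=e_j+\mu_j\Big(\int_{C_j}u-m_j\Big)-p_j\big(|C_j|-\lambda_j\big)+O\big(r\|u-u_j\|^2_{C^1(C_j)}\big).\label{Ej}
\end{gather}
\end{lem}

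\begin{proof}
Let $v=u-u_j$ and $\kappa=\mu(h_j)-\mu_j$. Then $-v_{xx}+Vv=\kappa+(\mu-\mu(h_j))$, where $V=\int_0^1W''(u_j+\theta v)d\theta$. On each side of $h_j$ we apply Lemma \ref{shape}. If the adjacent interval has length at most $3R$, we use the whole interval, at whose ends $v$ vanishes. Otherwise we use its first $\frac32R$, and the far end contributes a negligible term in $C_j$.

The Dirichlet solutions with right-hand side $\kappa$ have one-sided derivatives $\pm k_\pm\kappa$ at $h_j$, with $k_\pm\sim1$. Since $v_x$ is continuous at $h_j$, \eqref{lin} gives the bound on $\kappa$. The same bound follows for $v_x(h_j)$, hence for $p(h_j)-p_j=\frac12(u_x^2-u_{j,x}^2)(h_j)$. Then \eqref{lin} gives the bound on $v$.

For \eqref{Ej}, expand the energy around $u_j$ and use that its energy density is $u_{j,x}^2+\mu_ju_j-p_j$. The derivative $u_{j,x}$ is zero or negligible on $\partial C_j$ and on the part of the half period outside $C_j$.
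\end{proof}

Let $\bar e(\ell)$ be the minimum of the energy on $H^1_0(0,\ell)$. It is classical \cite{CI} that the nonnegative minimizer is unique, depends continuously on $\ell$, vanishes for small $\ell$, and has a maximum $\bar u(\ell)$ which is nondecreasing in $\ell$. Since $\bar e'=W(\bar u)$, the function $\bar e$ is concave and increases to $\sigma$. For large $\ell$ it is the value of $e$ at $(m,\lambda)=(0,\ell)$. We choose $N\in\mathbb N$ such that
$$\ell_*:=\frac\Lambda{2N}=5\ln\frac1b+O(1),\qquad\text{and set}\quad\cE_*=2N\bar e(\ell_*),\qquad\delta=\int_0^\Lambda|\mu_x| .$$

\begin{lem}\label{slow}
Let $u$ have zero mean, $\cE\le\cE_*$ and $\delta\le b^7$. Then $\rho<b^4$ everywhere. Moreover, if $2n$ is the number of zeros of $u$, then:
\begin{itemize}
\item[(i)] for $n=1$, we have $\cE\le\frac32+C\Lambda\delta^2$;
\item[(ii)] for $n\ge N$, we have $|\cE-2n\bar e(\frac\Lambda{2n})|\lesssim b^{-12}\Lambda\delta^2$ and $L\lesssim\ell_*+b^{-6}\Lambda\delta$.
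\end{itemize}
\end{lem}

\begin{proof}
Some unit interval carries energy $o(1)$. Testing the definition of $\mu$ there and using $\delta=o(1)$, we get $\mu=o(1)$ everywhere. Hence $|u|\le2$ by the maximum principle, and $p=o(1)$ by \eqref{p}. By Lemma \ref{shape} each zero costs energy $\sigma-o(1)$, so $n\le(1+o(1))N$. Each of the sets $\{\pm u>0\}$ has measure $(\frac12+o(1))\Lambda$. Therefore the longest interval of each sign has length $\ell^\pm\ge(1-o(1))\ell_*$.

Let $x_0$ be the midpoint of this interval. The function $v=u-u_\pm(\mu(x_0))$ solves $-v_{xx}+Vv=O(\delta)$, with $V\ge(0.9)^2$ except within distance $C$ of the ends. Thus $|F_\pm(x_0)|\lesssim(v^2+v_x^2)(x_0)\lesssim\delta^2+e^{-0.9\ell^\pm}$. By \eqref{F},
$$\sup\rho\lesssim\delta+e^{-0.9\ell^+}+e^{-0.9\ell^-}\ll b^4 .$$

If $n=1$, this gives $\rho\lesssim\delta+\Lambda^{-1}$. The same comparison gives $||u|-1|+|u_x|\lesssim\sup\rho+e^{-cz}$. Hence $\cE\le2\sigma+o(1)+C\Lambda\delta^2$, which is (i).

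If $n\ge N$, there is an interval of each sign of length at most $(1+o(1))\ell_*$. By \eqref{GT} the $F^j$ differ from one another by $O(\delta)$, up to a negligible term. Hence $F^j_\pm\ge b^6$ for all $j$. So all intervals are shorter than $2R$, the cells tile the circle, and there are no negligible terms. We have $\sum\lambda_j=\Lambda$ and, since $u$ has zero mean, $\sum m_j=O(\Lambda\delta)$. It follows that
$$(m_j,\lambda_j)=\big(0,\tfrac\Lambda{2n}\big)+O(b^{-6}\delta).$$
Near this point $e(m,\lambda)$ has bounded Hessian, and $\partial_me=\mu$ vanishes at it. Expanding $e_j$ in \eqref{Ej} and summing gives the first claim of (ii). The second follows from $|\int_{C_j}u|\lesssim b^{-6}\delta$, which bounds the primitive of $u$.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}

Equation \eqref{CH} generates a global semiflow on periodic $H^1$ functions. For positive times the solutions are smooth, and depend continuously on the data together with all their derivatives (see e.g.\ \cite{T}). The semiflow preserves the mean and evenness, and it commutes with $u\mapsto-u$. The dissipation $D=\int\mu_x^2$ satisfies
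\begin{equation}\label{D}
\dot\cE=-D,\qquad\delta^2\le\Lambda D,\qquad\dot D=-2\int\big(u_{xt}^2+W''(u)u_t^2\big)\le D ,
\end{equation}
where we used $W''\ge-\frac12$ and $\|u_t\|_2^2\le D^{1/2}\|u_{xt}\|_2$.

\begin{proof}[Proof of Theorem \ref{main}]
We take $\eps\le\gamma/16$ and proceed in four steps.

\textbf{Step 1.} We construct a sphere of initial data. Let $\Sigma=\{\xi\in\re^{N+1}:\sum|\xi_i|=\Lambda/2\}$. Given $\xi\in\Sigma$, divide $[0,\Lambda/2]$ into consecutive intervals of lengths $|\xi_i|$, as in the Hobby--Rice theorem \cite{HR}. Reflect evenly, and merge the first and the last interval with their mirror images. On each of the resulting $2N$ intervals of the circle put the nonnegative Dirichlet minimizer, multiplied by the sign of $\xi_i$.

This defines a continuous odd map $\xi\mapsto u^\xi$ into the even $H^1$ functions. By concavity of $\bar e$ we have $\cE(u^\xi)\le\cE_*$. Let $K$ be the set of those $\xi$ for which $u^\xi$ has zero mean. It is compact, symmetric and nonempty.

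\textbf{Step 2.} We show that most times are quiet. Consider the solution starting from $u^\xi$, with $\xi\in K$. Call $t$ \emph{active} if $t\le2/b$, or if $\delta>b^7$ at some time in $[t-1/b,t+1/b]$. For an active $t>2/b$, \eqref{D} gives $\int_{t-1-1/b}^{t+1/b}D\gtrsim b^{14}/\Lambda$. Since $\int_0^\infty D\le\Lambda$, Fubini's theorem yields
\begin{equation}\label{active}
|\{t\text{ active}\}|\lesssim b^{-15}\Lambda^2 .
\end{equation}
By Lemma \ref{slow}, all other times are quiet.

At a quiet time the solution has $2n(t)\ge2$ zeros, all simple. In particular $u(0,t)\ne0$, because $u$ is even. By \eqref{active}, any two quiet times are joined by a finite chain of quiet times with gaps at most $\Lambda^3$. Proposition \ref{count} now shows that $n(t)$ is nonincreasing, and that $u(0,t)$ has the same sign at all quiet times with a given value of $n(t)$.

\textbf{Step 3.} We select the solution. For $1\le n\le N$, let $U_n^\pm$ be the set of $\xi\in K$ whose solution has a quiet time with $n(t)=n$ and $\pm u(0,t)>0$. For $n=N$ we require in addition that $\delta(t)<\Lambda^{-2}$ at this time. These sets are open in $K$, and $U_n^-=-U_n^+$. By Step 2, $U_n^+\cap U_n^-=\emptyset$.

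The sets $U_n^\pm$ cover $K$. Indeed, \eqref{D} implies $\delta(t)\to0$, so all large times are quiet. At such times $n(t)>N$ is excluded by Lemma \ref{slow}(ii), since $2n\bar e(\frac\Lambda{2n})>\cE_*$ for $n>N$.

The functions $f_n(\xi)=\dist(\xi,K\setminus U_n^+)-\dist(\xi,K\setminus U_n^-)$ are continuous and odd on $\Sigma$. On $K$, the function $f_n$ vanishes exactly outside $U_n^+\cup U_n^-$. By the Borsuk--Ulam theorem the map
$$\Sigma\ni\xi\mapsto\Big(\int u^\xi,\ f_2,\dots,f_{N-1},\ f_1-f_N\Big)\in\re^N$$
has a zero. This zero lies in $K$, and $f_1=f_N\ne0$ there by the covering property. The corresponding solution has a quiet time with $n=N$ and $\delta<\Lambda^{-2}$, a quiet time with $n=1$, and no quiet time with $1<n<N$.

\textbf{Step 4.} We estimate the transit time. Let $t_*$ be the supremum of the quiet times with $n=N$ and $\delta<\Lambda^{-2}$. It is finite because $n$ is nonincreasing. Lemma \ref{slow}(ii) gives $L(t_*)\lesssim\ln\Lambda$, and $E(t_*)\le\sigma/\ell_*$. Apart from active times, the times $t>t_*$ with $\cE(t)>2$ are of two kinds.

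If $n(t)=N$, then $D\ge\Lambda^{-5}$. By Lemma \ref{slow}(ii), the function $X=\cE_*-\cE+\Lambda^{-3}$ satisfies $\dot X\gtrsim b^{12}\Lambda^{-2}X$ at such times. Since $X$ is nondecreasing and takes values in $[\Lambda^{-3},\Lambda]$, these times have measure $\lesssim b^{-12}\Lambda^2\ln\Lambda$.

If $n(t)=1$, then $-\dot\cE\gtrsim\Lambda^{-2}(\cE-\frac32)$ by Lemma \ref{slow}(i). These times have measure $\lesssim\Lambda^2\ln\Lambda$.

Together with \eqref{active} this shows that $\cE\le2$ from the time $t_*+\Lambda^{2+16\eps}$ on. Then $L\gtrsim\Lambda$ by \eqref{two}. It remains to take $t_*$ as the origin of time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Restart the solution of Theorem \ref{main} at the last time at which $L=\Lambda^{1-2\gamma}$, and take $T=\Lambda^{3-3\gamma}$. Then $T\gg L(0)^3\gg1\gg E(0)$, and
$$T^{\frac{\alpha+\beta}3}\fint_0^TE^\alpha L^{-\beta}\lesssim\Lambda^{(1-\gamma)(\alpha+\beta)}\Big(\Lambda^{-1+4\gamma}\Lambda^{-(1-2\gamma)\beta}+\Lambda^{-\alpha-\beta}\Big).$$
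For $\gamma$ small the right-hand side tends to zero.
\end{proof}

\section{A modified energy for periodic equilibria}

Let $\chi$ be smooth and nondecreasing on $[0,\infty)$, with $\chi(x)=x^k$ near $0$ for an integer $k\ge200/\eps$, and $\chi=1$ on $[1,\infty)$. We set
$$w(x)=\chi(x/b),\qquad\hat w(x)=w(x)\mathbf 1_{\{0<x<2b\}},\qquad\bar F=F_++F_- .$$
Note that $w(2x)+|x^iw^{(i)}(x)|\lesssim w(x)$ for each $i$.

A large constant $A$ will be fixed at the very end of the proof. Constants are independent of $A$ unless it appears as an index. The terms $o(1)$ and the lower bound on $\Lambda$ may depend on $A$.

\begin{lem}\label{ent}
There are a symmetric function $s$ on $\{e^{-4R}\le F_\pm\le b^{1/5}\}$ and an even $C^2$ function $\Theta$ on $\{||u|-1|\le b^{1/10}\}$ with the following properties. Define $g$, $\pi$ and $G$ by
\begin{equation}\label{gpi}
ds=g\,dm-\pi\,d\lambda,\qquad\pm g-\pi=G(F_\pm,F_\mp).
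\end{equation}
\begin{itemize}
\item[(i)] At a point $(f,f')$ we have $|\nabla G|\le C_Aw(f+f')$ and
$$\partial_1G\ge\tfrac13w(f+f')+A\hat w(f)\mathbf 1_{\{f'\le b^{3/4}\}},\qquad|\partial_2G|\le\big(C\mathbf 1_{\{f+f'\le b\}}+o(1)\big)w(f+f').$$
\item[(ii)] With $y=2(1-|u|)$ we have $\frac13w(|y|)+A\hat w(y)\le\Theta''(u)\le C_Aw(|y|)$.
\item[(iii)] If $F_\pm\le e^{-R}$, then $g-\Theta'(u_\pm)$, $\,gu_\pm-\pi-\Theta(u_\pm)$ and $u_\pm\nabla_\ell g-\nabla_\ell\pi$ are negligible. Here $\nabla_\ell$ is the gradient in the coordinates $(\ell_+,\ell_-)$.
\item[(iv)] The differences $(s,g,\pi)-(e,\mu,p)$ and $(\Theta,\Theta')-(W,W')$ are $O(r^Cb)$. They vanish for $\bar F\ge b^{1/2}$ and for $|y|\ge b^{1/2}$, respectively.
\item[(v)] For $\bar F\le b^{3/2}$ the quantities $s-\sigma$, $g$, $\pi$ are negligible. So is $\Theta$ for $|y|\le b^{3/2}$.
\end{itemize}
\end{lem}

For $s=e$ one would have $G(f,f')=f$. Property (iii) says that $s$ is compatible with the bulk density $\Theta$ inside long intervals.

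\begin{proof}
\textbf{Step 1.} We start on the boundary $F_-=0$, and write $f=F_+$. There \eqref{ell}, with $\ell_-$ as a free variable, takes the form
$$m=M(f)+\lambda u_-,\qquad e=\sigma+e^0(f)+\lambda W(u_-).$$
We have
$$M'=-\tfrac1f\big(1+O(f\ln f)\big),\qquad e^0=-\tfrac f2+O(f^2\ln f),\qquad u_-=-1+\tfrac f2+O(f^2),$$
and these expansions may be differentiated. Letting $F_-\to0$ in \eqref{gibbs} gives $(e^0)'=\mu M'$. For a function $Z$ to be chosen, define $s_0$, $s_1$ and $\Xi$ by
\begin{equation}\label{compat}
s_0=we^0-\tfrac12Z,\qquad s_1'=\frac{u_-'}{M'}\,s_0',\quad s_1(0)=0,\qquad\Xi=s_1-wW(u_-).
\end{equation}

Let $0\le\psi\le1$ be a cut-off equal to $1$ on $[0,3]$ and to $0$ beyond $4$, and let $\psi_1\ge0$ be a bump function in $(1,2)$. Let $Z_0=O(f^{k+1})$ solve $(fZ_0')'=3Aw(f)\psi(f/b)$. Beyond $4b$ it is an affine function of $\ln f$. We set
$$Z(f)=Z_0(f)\,\psi\Big(\frac f{Bb}\Big)+\kappa b\,\psi_1\Big(\frac f{Bb}\Big).$$
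For $f\ge4Bb$ we have $s_1'=\mu u_-'$, so $\Xi$ is constant there. Since $u_-'/M'=-\frac f2(1+o(1))$, this constant equals
$$b^2\Big(O(AB\ln B)-\tfrac14\kappa B\big(\textstyle\int\psi_1+o(1)\big)\Big).$$
We choose $\kappa=O(A\ln B)$ so that it vanishes. If $B=B(A)$ is large, then
\begin{equation}\label{Z}
(fZ')'\ge3Aw(f)\psi(f/b)-\tfrac14\mathbf 1_{\{f\ge b\}} .
\end{equation}
Both $Z$ and $\Xi$ vanish beyond $4Bb$, and
\begin{equation}\label{symb}
|f^iZ^{(i)}|\le C_Afw(f),\qquad|f^i\Xi^{(i)}|\le C_Af^2w(f)\qquad(i\le3).
\end{equation}

\textbf{Step 2.} We define $s$. Let $0\le\vartheta\le1$ be a logarithmic cut-off, equal to $1$ below $b^{2/3}$ and to $0$ above $b^{1/2}$, with $|x^i\vartheta^{(i)}(x)|\lesssim1/r$ for $1\le i\le3$. Set
$$s=\sigma+w(\bar F)(e-\sigma)+\vartheta(\bar F)\sum_\pm\big(\lambda\,\Xi(F_\pm)-\tfrac12Z(F_\pm)\big).$$
To compute $g$ and $\pi$, we apply \eqref{gpi} to the vector fields $X_\pm=-F_\pm\,\partial/\partial F_\pm$. By \eqref{ell}, the functions $X_\pm m\mp\frac12$ and $X_\pm\lambda-\frac12$ are polynomials in $\ell=(\ell_+,\ell_-)$ whose coefficients are analytic in $F$ and vanish at $F=0$. Solving the $2\times2$ system and using \eqref{symb}, we get
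$$G(F_+,F_-)=F_+\partial_{F_+}\Psi+\mathcal R(F,\ell),\qquad\Psi=Y(\bar F)+\vartheta(\bar F)\big(Z(F_+)+Z(F_-)\big),$$
where $Y(x)=xw(x)$. With $F$ and $\ell$ regarded as independent variables, the remainder satisfies
\begin{equation}\label{rem}
|\partial_F^i\partial_\ell^{i'}\mathcal R|\le C_Ar^Cw(\bar F)\bar F^{2-i}\qquad(i\le1,\ i'\le2).
\end{equation}

Since $\partial\ell_-/\partial F_-$ is of order $1/F_-$, we need to know more about $\partial_{\ell_-}\mathcal R$. Take $F_-=0$, $\ell_+=\ell_+(F_+,0)$ and $\ell_-$ arbitrary. Then $s=\sigma+s_0+\lambda s_1$, and the system reads
$$s_1=gu_--\pi,\qquad s_0'+\lambda s_1'=g\,(M'+\lambda u_-').$$
By \eqref{compat} its solution is
\begin{equation}\label{dil}
g=s_0'/M'=s_1'/u_-',\qquad\pi=gu_--s_1,
\end{equation}
which does not depend on $\ell_-$. So $\partial_{\ell_-}\mathcal R$ vanishes at these points, and \eqref{rem} gives $|\partial_{\ell_-}\mathcal R|\le C_Ar^Cw(\bar F)\bar FF_-$ on the family of equilibria. The same holds with the signs exchanged. Hence the total gradient of $\mathcal R$ with respect to $F$ is $o(w(\bar F))$. The terms of $\nabla G$ which contain derivatives of $\vartheta$ are also $o(w(\bar F))$. Thus
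$$\partial_1G=Y'+fY''+\vartheta\,(fZ')'+o(w),\qquad\partial_2G=fY''+o(w),$$
where $Y$, $\vartheta$ and $w$ are evaluated at $f+f'$. Now $Y'\ge w$, and
$$|fY''|\le C\frac f{f+f'}\,w(f+f')\mathbf 1_{\{f+f'\le b\}}\le\tfrac14w(f+f')+C\hat w(f)\mathbf 1_{\{f+f'\le b\}} .$$
Together with \eqref{Z}, this proves (i) for large $A$.

\textbf{Step 3.} We define $\Theta$ near $-1$ and extend it evenly. For $u\ge-1$ we set $\Theta(u_-(f))=s_1(f)$. Then $\Theta'=g$ by \eqref{dil}, so that $\Theta''=Y'+fY''+(fZ')'+o(w)$ with $f=(1+o(1))y$. This gives (ii) for $y\ge0$.

For $u<-1$ we integrate $w(|y|)W''(u)$ twice, starting from $-1$. For $|y|\ge b$ the result differs from $W$ by an affine function of size $O(b|y|)$. We remove this function with the cut-off $\psi(|y|/Bb)$, which changes the second derivative by $O(1/B)$. This gives (ii) for $y<0$.

By \eqref{dil}, the quantities in (iii) vanish on $F_\pm=0$. Since $g$ and $\pi$ have $C^2$ norm at most $\Lambda$ as functions of $(F,\ell)$, (iii) follows. Properties (iv) and (v) are read off from the formulas, using $w(b^{3/2})\le\Lambda^{-100}$.
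\end{proof}

\section{Regularity of the flux}

In this section $u$ is a solution of \eqref{CH}. We set $H=b^{-1/100}$, which is larger than any fixed power of $r$.

\begin{lem}\label{reg}
{\rm(i)} If $|u|\le C$ on $S=(x-2,x+2)\times(t-2,t]$, then every derivative of $u$ is bounded at $(x,t)$. Moreover $\mu_x$, each of its derivatives, and $\nabla_{x,t}(\mu,p)$ are bounded at $(x,t)$ by $C\|\mu_x\|_{L^2(S)}$.

{\rm(ii)} Let $|u|\le2$ within distance $1$ of a point, and let $\iint\mu_x^2\le b^{2/3}$ on the square of side $20H$ centered at that point. Then $\osc(\mu,p)\lesssim Hb^{1/3}$ on the concentric square of side $10H$.
\end{lem}

\begin{proof}
Part (i) is interior parabolic regularity, first for $u_t+u_{xxxx}=(W'(u))_{xx}$ and then for the linear equation $\phi_t+\phi_{xxxx}=(W''(u)\phi_x)_x$ solved by $\phi=\mu_x$. Note that
\begin{equation}\label{mut}
u_t=\mu_{xx},\qquad\mu_t=\cL u_t,\qquad p_t=u_xu_{xt}-u_{xx}u_t+u\mu_t,\qquad\cL:=-\partial_x^2+W''(u).
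\end{equation}

For (ii), it suffices by (i) to bound $u$ away from the boundary of the square. Let $\beta(t)=\int|\mu_x|dx$, taken across the square, so that $\int\beta^2dt\le1$. A smooth average of $u$ around the center, at unit scale, changes by $O(Hb^{1/3})$ in time. So it stays bounded.

We compare $u$ with barriers of the form $\text{const}\pm C/(1-(x-x_0)^2)$ in the equation $-u_{xx}+W'(u)=\mu$. This shows that $\pm\mu\ge M\gg1$ forces $\pm u\gtrsim M^{1/3}$, and that $|u|\lesssim1+\sup|\mu|^{1/3}$. The first fact gives $|\mu|\lesssim1+\beta$. The second then gives $|u|^3+|u_x|+|u_{xx}|\lesssim1+\beta$. For a cut-off $\varphi(x)\ge0$ at unit scale, it follows that
$$\frac d{dt}\int\varphi q=\int\big(-\varphi\mu_x-\varphi_x\mu+(\varphi_xu_x)_x\big)\mu_x\le C(1+\beta^2).$$
Every unit time interval contains a time with $\beta\le1$, at which $\int\varphi q\le C$. Hence $\int\varphi q$ is bounded at all times, and so is $u$.
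\end{proof}

We tile the $(x,t)$-plane by boxes $Q$ of size $r\times r^2$. If $Q'=Q+(ir,i'r^2)$, we write $|Q'-Q|=\max(|i|,|i'|^{1/2})$, and $KQ$ is the union of the boxes with $|Q'-Q|\le K$. A box is \emph{tame} if $\rho\le b^{1/4}$ within distance $H/2$ of it. Near a tame box the zeros are at least $4c_0r$ apart, for some $c_0>0$. By interpolation, $\mu_x$, $u_t$ and the velocities $\dot h_j$ are $O(\Lambda^{-c})$ there. We set
$$j_Q^2=\fint_Q\mu_x^2,\qquad\rho_Q=\sup_Q\rho,\qquad d_Q=w(\rho_Q+rj_Q)\,j_Q^2 .$$
For tame $Q$, let $a_Q$ be the least number $a_Q\ge\Lambda^{-10}$ such that
\begin{equation}\label{aQ}
w_Qa_Q^2\ge\sum_{|Q'-Q|\le r}\frac{d_{Q'}}{(1+|Q'-Q|)^4},\qquad\text{where }w_Q:=w(\rho_Q+ra_Q).
\end{equation}
The kernel is summable, so $j_Q\le a_Q\lesssim\Lambda^{-c}$. The next lemma says that, measured in units of $a_Q$, the flux is asymptotically constant between consecutive zeros.

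\begin{lem}\label{flux}
Fix $K$, let $Q$ be tame, and write $a=a_Q$. On $KQ$ we have
\begin{equation}\label{osc}
\osc(\mu,p)\lesssim ra,\qquad\sup_t\int\mu_x^2\,dx\lesssim ra^2,\qquad|\mu_x|+|u_t|+|\dot h_j|\lesssim r^2a .
\end{equation}
Moreover, there are constants $|J_I|\lesssim a$, one for each interval $I$ between consecutive zeros, and a function $\omega(t)\ge0$ with $\fint\omega^2dt=o(1)$, such that in $KQ$:
\begin{itemize}
\item[(i)] $\int_I|\mu_x-J_I|\,dx\le\omega ra$, and $|\mu_x-J_I|\le\omega a$ at the points of $I$ where $z\ge c_0r$;
\item[(ii)] if the zero $h_j$ separates $I$ from $I'$, and $u$ has sign $\eta$ in $I$, then $|\dot h_j-\frac\eta2(J_{I'}-J_I)|\le\omega a$.
\end{itemize}
These estimates are uniform in $u$ and $Q$.
\end{lem}

\begin{proof}
\textbf{Step 1.} We prove a Caccioppoli inequality. Let $\vartheta_j(x)$ be a cut-off at scale $r$, equal to $1$ within distance $c_0r/2$ of $h_j$ and supported within distance $c_0r$. Set $\psi_j=\vartheta_ju_x$. Since $\cL u_x=\mu_x$, Lemma \ref{shape} gives $\cL\psi_j=O(\Lambda^{-c})$. We decompose
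$$u_t=v-\sum\dot h_j\psi_j,\qquad\text{so that }v(h_j)=0.$$
Let $\varphi$ be a cut-off for $KQ$ in $2KQ$ at the parabolic scale $r$, chosen independent of $x$ on the support of each $\vartheta_j$. By \eqref{mut},
$$\frac d{dt}\int\tfrac12\varphi^2\mu_x^2=\int\varphi\varphi_t\mu_x^2-\int\cL u_t\,\big(\varphi^2u_t+2\varphi\varphi_x\mu_x\big).$$
In the last integral, every term containing some $\psi_j$ can be written with a factor $\cL\psi_j$. So we may replace $u_t$ by $v$, up to quadratic terms with coefficients $O(\Lambda^{-c})$. Next,
$$\int\varphi^2v\,\cL v=\int\varphi v\,\cL(\varphi v)-\int\varphi_x^2v^2\ge c\|\varphi v\|_{H^1}^2-\int\varphi_x^2v^2$$
by the coercivity in Lemma \ref{shape}. In $\int\varphi\varphi_x\mu_x\cL v$ we integrate by parts once and use Young's inequality. All remaining terms are quadratic, with coefficients $O(r^{-2})$, in quantities controlled by Lemma \ref{reg}(i). With $\bar\jmath^{\,2}=\fint_{3KQ}\mu_x^2$ we obtain, on $KQ$,
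\begin{equation}\label{cacc}
\sup_t\fint\mu_x^2\,dx+r^2\fint_{KQ}(v^2+v_x^2)\lesssim\bar\jmath^{\,2},\qquad\osc(\mu,p)\lesssim r\bar\jmath .
\end{equation}
The oscillation in $x$ is bounded using \eqref{p}. For the oscillation in $t$, we average \eqref{mut} against a bump of width $\sim r$ supported where $u_t=v$.

\textbf{Step 2.} We bound the growth of the flux. It suffices to show that any sequence of solutions and tame boxes, with $\Lambda\to\infty$, has a subsequence along which the lemma holds. We claim that, along a subsequence and for each fixed $Q'-Q$, eventually
\begin{equation}\label{jj}
j_{Q'}^2\le a^2+Cd_{Q'}/w_Q,
\end{equation}
with $C$ independent of $Q'-Q$.

If $\rho_Q/(ra)$ stays bounded, then $j_{Q'}\ge a$ implies $w(rj_{Q'})\gtrsim w_Q$, and \eqref{jj} follows. Otherwise we may assume $ra=o(\rho_Q)$. Then $rj_{Q'}=o(\rho_Q)$, because $rj_{Q'}\gtrsim\rho_Q$ would give $d_{Q'}\gg w_Qa^2$, contrary to \eqref{aQ}. By \eqref{cacc} we get $\rho_{Q'}=(1+o(1))\rho_Q$, and \eqref{jj} follows again.

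Summing \eqref{jj} and using \eqref{aQ}, we find
\begin{equation}\label{growth}
\limsup\ a^{-2}\fint_{K'Q}\mu_x^2\le CK'\qquad\text{for every }K'\ge1 .
\end{equation}
With \eqref{cacc} and Lemma \ref{reg}(i), this proves \eqref{osc}.

\textbf{Step 3.} We pass to the limit. Rescale $Q$ to unit size and set $\hat\mu=(\mu-\mu_0)/(ra)$, where $\mu_0$ is the value at the center. Along a subsequence, the zeros converge to a discrete set which does not depend on time. The functions $\hat\mu$ are locally bounded in $L^\infty_tH^1_x$. Away from the zeros, $\hat\mu_{xx}$ is locally bounded in $L^2$ by \eqref{cacc}, and
$$\hat\mu_t=W''(u)\hat\mu_{xx}-r^{-2}\hat\mu_{xxxx},\qquad W''(u)\to1 .$$
By the Aubin--Lions lemma, $\hat\mu_x$ converges locally in $L^2_tC^0_x$ away from the zeros. In each limiting interval, the limit of $\hat\mu$ solves the heat equation for all $t\in\re$.

Its boundary values are constant in time. Indeed, \eqref{GT} and \eqref{osc} give
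\begin{equation}\label{GT2}
|\mu(h_j)-\mu_j|+|p(h_j)-p_j|\lesssim\sqrt r\,a=o(ra),
\end{equation}
while $|\dot F^j_\pm|\lesssim F^j_\pm\max_i|\dot h_i|\lesssim\Lambda^{-c}a$.

By \eqref{growth} the limit grows at most polynomially. In a bounded interval it is therefore affine and stationary, because the Dirichlet heat semigroup decays exponentially. In an unbounded interval we reach the same conclusion by odd reflection, if there is an endpoint, and the interior estimate $|\hat\mu_{xx}|^2\lesssim K'^{-2}K'\to0$.

Let $J_I/a$ be the limiting slope. Then (i) follows, since by \eqref{osc} the region $z\le\theta r$ contributes $O(\sqrt\theta\,ra)$ to the integral. For (ii), integrate $\mu_{xx}=v-\dot h_ju_x$ over $|x-h_j|\le\theta r$. By \eqref{cacc}, the integral of $v$ is $O(\sqrt\theta\,a)$ in quadratic mean over time. Let $\Lambda\to\infty$ and then $\theta\to0$.
\end{proof}

\section{Proof of Proposition \ref{count}}

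\textbf{Step 1.} We define the Lyapunov functional. Moving $t_1$ by less than $r^2$, we may assume that the boxes tile $[0,\Lambda]\times[t_0,t_1]$. We set
$$\cD=\sum_Qr^3d_Q,$$
where the sum is over these boxes. During the quiet windows around $t_0$ and $t_1$ we have $|\mu_x|\lesssim b^2$ by interpolation, so $d_Q$ is negligible there. Hence \eqref{aQ} gives
\begin{equation}\label{sum}
\sum_{Q\text{ tame}}r^3w_Qa_Q^2\lesssim\cD+\Lambda^{-10}.
\end{equation}
We apply Lemma \ref{flux} with a fixed $K\gg C_0$. A term located in a tame box $Q$ is called an \emph{error} if it is bounded by
$$r\,w_Qa_Q^2\big(o(1)+C_A\omega+C_A\omega^2\big)$$
plus a negligible quantity. By \eqref{sum}, the time integral of all the errors below is at most $o(1)\cD+\Lambda^{-9}$.

Let $\mathcal W=\{\rho\ge b^{1/4},\ t_0\le t\le t_1\}$. Let $\zeta(x,t)\in[0,1]$ be a periodic $\frac1H$-Lipschitz function which vanishes within distance $H$ of $\mathcal W$ and equals $1$ beyond distance $2H$. Near its support all boxes are tame, so the cells $C_j$ are defined there. The complement of the cells is the \emph{bulk} $\Omega=\{z>R\}$. With $(s_j,g_j,\pi_j)=(s,g,\pi)(F^j)$, and in analogy with \eqref{Ej}, we set
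\begin{gather*}
S_j=s_j+g_j\Big(\int_{C_j}u-m_j\Big)-\pi_j\big(|C_j|-\lambda_j\big),\\
\tilde\cE=\cE+\sum_j\zeta(h_j,t)\,(S_j-E_j)+\int_\Omega\zeta\,\big(\Theta(u)-q\big).
\end{gather*}
The function $\tilde\cE$ is Lipschitz in time. At $t_0$ and $t_1$ we have $\zeta\equiv1$. So, if $n_i$ is the number of zeros at time $t_i$, Lemma \ref{ent}(v) gives
\begin{equation}\label{ends}
\tilde\cE(t_i)=\sigma n_i+O(\Lambda^{-10}).
\end{equation}

\textbf{Step 2.} We differentiate $\tilde\cE$. We call the endpoints of the cells \emph{junctions}, and write $\dot x$ for their velocity. The relevant fluxes through a junction are
$$\Phi^E=\mu\mu_x+u_xu_t+q\dot x,\qquad\Phi_j=g_j\mu_x+(g_ju-\pi_j)\dot x,\qquad\Phi_\Omega=\Theta'(u)\mu_x+\Theta(u)\dot x .$$
We have $\dot E_j=[\Phi^E]_{\partial C_j}-\int_{C_j}\mu_x^2$. By \eqref{gpi},
$$\dot S_j=[\Phi_j]_{\partial C_j}+\dot g_j\int_{C_j}(u-u_j)-\int_{C_j'}(\dot g_ju_j-\dot\pi_j),$$
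where $C_j'$ is the part of the half period of $u_j$ which lies outside $C_j$. The last term is negligible by Lemma \ref{ent}(iii). The middle term is an error, because $|\dot g_j|\le C_Aw_Q|\dot F^j|\le\Lambda^{-c}w_Qa_Q$ and $|u-u_j|\lesssim ra_Q$. Therefore, up to errors,
\begin{equation}\label{bal}
\frac{d\tilde\cE}{dt}=-\int(1-\zeta)\mu_x^2+\sum_{\text{junctions}}\zeta\,T-\int_\Omega\zeta\,\Theta''(u)u_x\mu_x+\mathcal C .
\end{equation}
Here $T$ is the flux $\Phi_j$ or $\Phi_\Omega$ on the left of the junction, minus the one on its right. The term $\mathcal C$ collects the contributions in which a derivative or an increment of $\zeta$, of size $O(r/H)$, multiplies one of
\begin{equation}\label{list}
\textstyle\int_{C_j}\mu_x^2,\qquad S_j-E_j,\qquad\Phi_j-\Phi^E,\qquad\Theta-q,\qquad(\Theta'-\mu)\mu_x-u_xu_t .
\end{equation}
The last two occur only in $\Omega$.

\textbf{Step 3.} We show that $\int|\mathcal C|\,dt\le o(1)\cD+\Lambda^{-9}$. Let $Q$ be a box which contributes to $\mathcal C$, and write $a=a_Q$. In the bulk, \eqref{lin} applied to $\cL u_x=\mu_x$ gives, with \eqref{osc},
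\begin{equation}\label{bulk}
|u_x|+|u_{xx}|\lesssim\sqrt r\,a .
\end{equation}
At the junctions $|u_x|\lesssim ra$, by \eqref{GT}.

Suppose for a moment that $(s,g,\pi,\Theta)$ is replaced by $(e,\mu,p,W)$. Then all quantities in \eqref{list} are $O(r^Ca^2)$. This follows from \eqref{Ej}, \eqref{osc}, the identity $W'-\mu=u_{xx}$, and
$$\Phi^E-\Phi_j=(\mu-\mu_j)\mu_x+u_xu_t+\big(u_x^2+(\mu-\mu_j)u-(p-p_j)\big)\dot x .$$
By Lemma \ref{ent}(iv), the actual quantities are thus $O(r^C(a^2+b))$. We distinguish two cases.

\emph{Case 1: $\rho_Q+ra\ge b^{1/3}$.} Then $w_Q=1$. Either $b\le a^2$, or $\rho\gtrsim b^{1/3}$ throughout $KQ$. In the latter situation the differences in Lemma \ref{ent}(iv) vanish, by \eqref{GT2} and \eqref{bulk}. In both situations the contribution is $O(r^CH^{-1}w_Qa^2)$, which is an error.

\emph{Case 2: $\rho_Q+ra<b^{1/3}$.} Since $a^2\le w_Qa^2+b^2$, the contribution is an error plus $O(r^Cb)$. There is a point of $\mathcal W$ within distance $3H$ of $Q$. By Lemma \ref{reg}(ii), $\iint\mu_x^2\ge b^{2/3}$ on the square of side $20H$ around $Q$. So some box $Q'$ which meets this square has $r^3j_{Q'}^2\gtrsim H^{-2}b^{2/3}$. In particular $rj_{Q'}\ge b$, and $d_{Q'}=j_{Q'}^2$. Each $Q'$ arises from at most $CH^2$ boxes $Q$. The terms $O(r^Cb)$ therefore add up to at most $r^CH^4b^{1/3}\cD=o(1)\cD$.

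\textbf{Step 4.} We estimate the main terms in \eqref{bal}. To each junction we attach a \emph{segment}, a slope $J$, and an affine function $y$ on the segment with $|y_x|=2|J|$. Let $Q$ be the box which contains the junction, $a=a_Q$, and let $I$ be the interval which contains it. We denote by $\eta$ the sign of $u$ in $I$.

\emph{(a) Junctions between a cell and the bulk.} The junction is $x=h_j\pm R$, and the segment joins it to $h_j$. Let $\tilde u$ be the affine function equal to $u_\eta(\mu_j)$ at $h_j$ and to $u$ at the junction. Let $J$ be its slope, and $y=2(1-|\tilde u|)$. By Lemma \ref{flux}, \eqref{GT2} and \eqref{bulk},
\begin{equation}\label{J}
|J|\lesssim a,\qquad J=J_I+O\big((\omega+o(1))a\big).
\end{equation}
By Lemma \ref{ent}(ii) and (iii), the coefficient $g_ju-\pi_j-\Theta(u)$ of $\dot x$ is a Taylor remainder of size $C_Aw_Q(ra)^2$, so it produces an error. Up to errors, we are left with
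\begin{equation}\label{Ta}
T=-J^2\int\Theta''(\tilde u)\,dx\le-\tfrac13J^2\int w(|y|)\,dx-A\mathcal S,\qquad\mathcal S:=J^2\int\hat w(y)\,dx,
\end{equation}
where the integrals extend over the segment.

\emph{(b) Junctions between two cells.} The junction is the midpoint of $I=(h_j,h_{j+1})$, and the segment is $I$. Let $y$ interpolate between $f'=F^j_{-\eta}$ and $f''=F^{j+1}_{-\eta}$, and define $J$ by $y_x=-2\eta J$. By \eqref{F}, \eqref{GT2} and Lemma \ref{flux}, the bounds \eqref{J} hold again, and $F^{j+1}_\eta-F^j_\eta=o(ra)$. In each term below we may therefore let $f$ denote either of $F^j_\eta$, $F^{j+1}_\eta$, at the cost of an error.

Let $J^\pm$ be the slopes of the two adjacent segments. By Lemma \ref{flux}(ii), the midpoint moves with velocity $\frac\eta4(J^++J^--2J)$, up to $O((\omega+o(1))a)$. Write $\Delta$ for the increment from $j$ to $j+1$. We have $|\Delta g|+|\Delta\pi|\le C_Aw_Qra$, and $u=\eta+o(1)$ at the midpoint. Hence, up to errors,
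\begin{align*}
T&=-J\Delta g-\tfrac\eta4(J^++J^--2J)\,\Delta(\eta g-\pi)\\
&=\tfrac\eta2J\,\big(G(f'',f)-G(f',f)\big)-\tfrac\eta4(J^++J^-)\big(G(f,f'')-G(f,f')\big).
\end{align*}
The first term equals $-J^2\int_I\partial_1G(y,f)\,dx$. Lemma \ref{ent}(i) gives, up to errors,
\begin{equation}\label{Tb}
T\le-\tfrac13J^2\int_Iw(y+f)\,dx-A\mathcal S+C(P^++P^-),
\end{equation}
where
$$\mathcal S:=\mathbf 1_{\{f\le b^{3/4}\}}J^2\int_I\hat w(y)\,dx,\qquad P^\pm:=|J^\pm|\,\Big|\int_{f'}^{f''}w(f+y)\mathbf 1_{\{f+y\le b\}}\,dy\Big| .$$
In $P^\pm$ we take for $f$ the value at the zero shared with the adjacent segment.

\emph{Claim}: if $\mathcal S^\pm$ denotes the quantity $\mathcal S$ of the adjacent segments, then, up to a negligible term,
\begin{equation}\label{cross}
P^\pm\lesssim A^{1/2}(\mathcal S+\mathcal S^\pm)+A^{-1/2}r\,w_Qa^2 .
\end{equation}

If $ra\ge A^{1/2}b$, then $w_Q=1$ and $P^\pm\lesssim ab$, which suffices. So we may assume that $ra<A^{1/2}b$ and $P^\pm\neq0$. Then $f\le b$, and all nearby $F^i$ are $O(A^{1/2}b)$. The indicator functions in $\mathcal S$ and $\mathcal S^\pm$ therefore equal $1$. Splitting the integral at $y=f$, we get
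$$P^\pm\lesssim a\,\Big|\int_{f'}^{f''}\hat w\,dy\Big|+|J^\pm|\,w(f)\min(ra,f).$$
If $|J|\le A^{-1/2}a$, the first term is $\lesssim A^{-1/2}rw_Qa^2$. Otherwise it is $\lesssim A^{1/2}\mathcal S$, because $\mathcal S=\frac12|J|\,|\int_{f'}^{f''}\hat w\,dy|$. If $|J^\pm|\le A^{-1/2}a$, the second term is $\lesssim A^{-1/2}rw_Qa^2$. Otherwise it is $\lesssim A^{1/2}\mathcal S^\pm$. Indeed, unless $f$ is negligible, the function $y$ of the adjacent segment starts from the value $(1+o(1))f$, so that
$$\mathcal S^\pm\gtrsim|J^\pm|\,w(f)\min(r|J^\pm|,f).$$
This proves the Claim.

Each segment enters \eqref{cross} for at most three junctions, and the variation of $\zeta$ between them produces errors only. For large $A$, the terms $A^{1/2}\mathcal S$ are therefore absorbed by the terms $-A\mathcal S$ in \eqref{Ta} and \eqref{Tb}.

\emph{(c) The bulk.} Here we set $J=\mu_x$ and $y=2(1-|u|)$. Estimate \eqref{lin}, applied to $u_x-J_I$, shows that $u_x=J_I+O((\omega+o(1))a)$. Hence, up to errors, $-\int\Theta''u_x\mu_x\le-\frac13\int J^2w(|y|)$.

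Put $\tilde\rho=y+f$ in case (b), and $\tilde\rho=|y|$ in cases (a) and (c). Integrating \eqref{bal} and using \eqref{ends} and \eqref{sum}, we arrive at
\begin{equation}\label{almost}
\sigma(n_1-n_0)+\tfrac13\mathcal G\le\big(CA^{-1/2}+o(1)\big)\cD+C\Lambda^{-9},\qquad\mathcal G:=\iint(1-\zeta)\mu_x^2+\zeta J^2w(\tilde\rho).
\end{equation}

\textbf{Step 5.} We show that
\begin{equation}\label{coer}
\cD\lesssim\mathcal G+\Lambda^{-10},
\end{equation}
with a constant independent of $A$. If $\zeta\le\frac12$ somewhere in $Q$, then $r^3d_Q\le3\iint_Q(1-\zeta)\mu_x^2$. Otherwise $Q$ is tame, and we claim that for each small fixed $\theta>0$
\begin{equation}\label{dQ}
d_Q\le C_\theta\fint_QJ^2w(\tilde\rho)+C\theta\,w_Qa^2 .
\end{equation}
By Lemma \ref{flux}, $\mu_x$ is close to $J_I$ in $L^1$. It is also close in $L^2$: by \eqref{cacc} and Lemma \ref{flux}(ii), $\sup_x|\mu_x|$ is $O(a)$ in quadratic mean over time, so $\mu_x^2$ cannot concentrate at the zeros. Therefore
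$$d_Q\le w_Qj_Q^2\le2w_Q\fint_QJ_I^2+o(w_Qa^2).$$
The intervals with $|J_I|\le\theta a$, and those which meet $Q$ in a length at most $\theta r$, contribute $O(\theta w_Qa^2)$.

For any other interval $I$, it suffices to show that $\tilde\rho\ge c_\theta(\rho_Q+ra)$ on half of $I\cap Q$ at the times when $\omega$ is small compared with $\theta^2$. These times make up a fraction $1-o(1)$ of the box. By \eqref{F}, \eqref{GT2} and \eqref{bulk} we have $\rho\lesssim\tilde\rho+(\omega+o(1))ra$. If $\rho_Q\ge C_1ra$ with $C_1$ large, \eqref{osc} then gives $\tilde\rho\gtrsim\rho_Q$. If $\rho_Q\le C_1ra$, we use instead that $\tilde\rho\ge|y|$ and that $y$ is continuous in $I$, with slope close to $-2\eta J_I$. This gives $\tilde\rho\gtrsim\theta^2ra$ on half of $I\cap Q$.

Thus \eqref{dQ} holds. Summing over $Q$, using \eqref{sum} and fixing $\theta$ small, we obtain \eqref{coer}.

\textbf{Step 6.} We now fix $A$ large. From \eqref{almost} and \eqref{coer} we conclude that
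$$\sigma(n_1-n_0)+c\,\cD\le\Lambda^{-8}.$$
In particular $n_1\le n_0$.

Suppose that $n_1=n_0$. Then $\cD\lesssim\Lambda^{-8}$, which forces $rj_Q\le b$ for every box. Assume that $\mathcal W$ is not empty, and let $(x,t')\in\mathcal W$ with $t'$ minimal. Up to time $t'$ we have $|u|\le2$, so Lemma \ref{reg}(i) applies. Let $t''$ be the last time before $t'$ at which $\rho(x,t'')=b^{1/2}$. For $t\in[t'',t']$, every box which meets $(x-2,x+2)\times(t-2,t]$ has $\rho_Q\ge b$, and hence $d_Q=j_Q^2$. Lemma \ref{reg}(i) and the Cauchy--Schwarz inequality give
$$b^{1/4}-b^{1/2}\le\int_{t''}^{t'}|\partial_t\rho(x,t)|\,dt\lesssim(\Lambda^3\cD)^{1/2}\lesssim\Lambda^{-2},$$
which is false. So $\mathcal W$ is empty, and by Lemma \ref{shape} all zeros remain simple. The proof of Proposition \ref{count}, and with it that of Theorem \ref{main}, is complete. \qed

\end{document}
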